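\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\den}{\operatorname{den}}

\begin{document}
\title[Double Recurrence with Multiplicative Weights]{A Wiener-Wintner Theorem for Double Recurrence with Multiplicative Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\mu,T)$ be an invertible probability-preserving system, let $f,g\in L^\infty(X)$, and let $a,b$ be distinct non-zero integers. We show that there is one set of full measure on which
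\[ \frac1N\sum_{n\le N}\phi(n)f(T^{an}\omega)g(T^{bn}\omega) \]
converges for every multiplicative function $\phi$, $|\phi|\le1$, that has a mean value on each arithmetic progression. This settles the multiplicative half of Problem 12 in Frantzikinakis' survey, with an exceptional set that does not depend on the weight.
\end{abstract}

\maketitle

\section{Introduction}

Bourgain's double recurrence theorem \cite{B90} is the bilinear analogue of Birkhoff's Theorem. Below, a \emph{system} $(X,\mu,T)$ is a probability space with an invertible measure-preserving map, $a,b$ are fixed distinct non-zero integers, and for $f,g:X\to\mathbb{C}$ we abbreviate
\[ \ba_\omega(n):=f(T^{an}\omega)g(T^{bn}\omega). \]

\begin{theorem}[Double Recurrence Theorem]\label{t:B}
If $f,g\in L^\infty(X)$, then $\frac1N\sum_{n\le N}\ba_\omega(n)$ converges for almost every $\omega$.
\end{theorem}

Splitting $n$ into residue classes, one finds that for almost every $\omega$ the limits
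\[ \hat{\ba}_\omega(\lambda):=\lim_N\frac1N\sum_{n\le N}\ba_\omega(n)e^{-2\pi i\lambda n},\qquad\lambda\in\mathbb{Q}/\Z, \]
all exist. We write $\den\lambda$ for the denominator of $\lambda$, and set
\[ \ba^Q_\omega(n):=\sum_{\den\lambda<Q}\hat{\ba}_\omega(\lambda)e^{2\pi i\lambda n}. \]

Let $\mathcal M$ be the set of multiplicative functions $\phi:\mathbb N\to\mathbb C$ with $|\phi|\le1$. We say that $\phi$ has \emph{convergent means} if it has a mean value on every arithmetic progression. All real-valued $\phi\in\mathcal M$ do, by Wirsing's theorem. Finite rotations show that this condition is necessary for the weighted averages $\frac1N\sum_{n\le N}\phi(n)\ba_\omega(n)$ to converge in every system. Frantzikinakis and Host \cite{FH} proved that it suffices for norm convergence. Problem 12 of \cite{F} asks for almost everywhere convergence, both for these weights and for the von Mangoldt function.

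Ter\"av\"ainen \cite{T} treated the M\"obius function, and Fornal and Krause \cite{FK} treated the von Mangoldt function together with a class of other arithmetic weights. Both arguments compare the weight with a model at a quantitative rate. A general $\phi\in\mathcal M$ offers no such rate: it may have mean zero on each progression and still imitate $n^{it_k}$, $t_k\to\infty$, over long runs of scales \cite[Appendix B]{MRT}. A proof for one fixed weight with vanishing means is claimed in the preprint \cite{A}; we have not verified it and do not use it. For $g=1$ one can combine Theorem \ref{t:B} with K\'atai's criterion \cite{Ka}. For general $g$ this criterion leads to averages of four functions, whose pointwise convergence is available in the literature under extra hypotheses, such as distality \cite{HSY} or mixing \cite{O}.

We solve the problem for all systems in Wiener-Wintner form, that is, uniformly in the weight.

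\begin{theorem}\label{t:main}
Let $(X,\mu,T)$ be a system and $f,g\in L^\infty(X)$. Then for almost every $\omega$
\[ \lim_{Q\to\infty}\ \limsup_{N\to\infty}\ \sup_{\phi\in\mathcal M}\Big|\frac1N\sum_{n\le N}\phi(n)\big(\ba_\omega(n)-\ba^Q_\omega(n)\big)\Big|=0. \]
\end{theorem}

\begin{cor}\label{c:main}
Let $f\in L^p(X)$ and $g\in L^q(X)$, where $p,q>1$ and $1/p+1/q<3/2$. There is a co-null set $X_{f,g}\subset X$ so that for all $\omega\in X_{f,g}$
\[ \lim_N\frac1N\sum_{n\le N}\phi(n)f(T^{an}\omega)g(T^{bn}\omega) \]
exists for all $\phi\in\mathcal M$ with convergent means. The limit is zero if these means all vanish.
\end{cor}

For bounded $f,g$ the corollary is immediate, since $\ba^Q_\omega$ is periodic. The general case follows by density from Lacey's bilinear maximal theorem \cite{La}, which holds in this range and controls all the weights at once.

\subsection{Proof Overview}
The argument is modelled on Krause's hard-analytic proof of polynomial Wiener-Wintner theorems \cite{Kr}. There the supremum over phases becomes a supremum over complete Weyl sums, and is handled by a ``variable coefficient'' multi-frequency estimate. One freezes the local Fourier coefficients of the input on a short interval, and uses a jump inequality to cover the path they trace across scales by few balls, an idea that goes back to \cite{B89}. At the centres one applies a single-scale estimate which has the supremum inside the norm. We run this scheme with the characters $\chi(n)n^{it}$ in place of Weyl sums. In the bilinear problem the relevant frequencies are dictated by the inputs, and we locate them with the other main tool of \cite{Kr}, the variational Carleson theorem \cite{O+}.

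Fix $\zeta\in C_c^\infty(1,4)$, and $\zeta_1\in C_c^\infty(1/2,8)$ equal to $1$ on $[1,4]$. The scale $L$ is a large power of two, and
\[ R=R(L):=\exp\big((\log L)^{1/3}\big). \]
Let $\mathcal T_L$ be the set of \emph{type II weights}
\[ w(n)=\zeta(n/L)\sum_{pm=n}\alpha_p\beta_m,\qquad|\alpha_p|\le\log P,\quad|\beta_m|\le1, \]
where $p$ runs over the primes in $[P,2P)$, and $P$ is a power of two with $\exp(\sqrt{\log L})\le P\le L^{1/10}$. Note that $|w|\lesssim\log L$ and $\sum_n|w(n)|\lesssim L$. The following reduction is the one behind \cite{Ka}.

\begin{lemma}\label{l:TK}
For each $\phi\in\mathcal M$ there is a linear combination $w^*$ of elements of $\mathcal T_L$, whose coefficients have $\ell^1$ norm $O(1)$, so that
\[ \frac1L\sum_n|\zeta(n/L)\phi(n)-w^*(n)|\lesssim(\log\log L)^{-1/2}. \]
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of primes in the admissible intervals $[P,2P)$, and let $\mathscr L:=\sum_{p\in\mathcal P}1/p\approx\log\log L$. Take
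\[ w^*(n):=\zeta(n/L)\mathscr L^{-1}\sum_{pm=n,\ p\in\mathcal P}\phi(p)\phi(m). \]
The coefficients $(\mathscr L\log P)^{-1}$ sum to $O(1)$. The integers divisible by some $p^2$, $p\in\mathcal P$, contribute negligibly. For the others the inner sum is $\phi(n)\#\{p\in\mathcal P:p|n\}$, and the Tur\'an-Kubilius inequality applies.
\end{proof}

Next we extract the major arcs. Let $\psi_1$ be smooth and even, with $\mathbf 1_{[-1,1]}\le\psi_1\le\mathbf 1_{[-2,2]}$, and put $\psi_B(t):=\psi_1(t/B)-\psi_1(2t/B)$ for $B\geq2$. From now on $Q,B\geq1$ are powers of two and $H:=QB$. For $w\in\mathcal T_L$, $n\in\Z$ and $u>0$ define
\begin{equation}\label{e:wQB}
w_{Q,B}(n,u):=\zeta_1(u)\sum_{Q\le\den\lambda<2Q}\ \sum_k\frac{w(k)}ke(\lambda(k-n))\int\psi_B(t)\Big(\frac{uL}k\Big)^{it}\frac{dt}{2\pi}.
\end{equation}
Summing over $B\le B_0$ produces an approximate identity of width $1/B_0$ in the variable $\log(uL/k)$. Hence for $L\le k\le4L$ and $\beta\in\R$,
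\begin{equation}\label{e:approxid}
\int\zeta_1(u)e(-\beta u)\sum_{B\le B_0}\int\psi_B(t)\Big(\frac{uL}k\Big)^{it}\frac{dt}{2\pi}\,du=\frac kLe(-\beta k/L)+O\Big(\frac{1+|\beta|}{B_0}\Big).
\end{equation}
For a weight $W(n,u)$ and $F,G:\Z\to\mathbb C$, set
\[ A_L^W(F,G)(y):=\frac1L\sum_nW(n,n/L)F(n+by)G(n+ay). \]
A sequence $w(n)$ is regarded as a weight that does not depend on $u$. Our task is to prove the following two estimates.

\begin{proposition}[Major Arcs]\label{p:major}
There is $c>0$ so that for all $Q,B$, all powers of two $Y$, and all $|F|,|G|\le1$, the bound
\[ \sup_{L\le Y:\ R(L)\geq Q,B}\ \sup_{w\in\mathcal T_L}|A_L^{w_{Q,B}}(F,G)(y)|\lesssim H^{-c} \]
holds for all but $O(H^{-c}Y)$ points $y\in[Y]$.
\end{proposition}

\begin{proposition}[Minor Arcs]\label{p:minor}
For $|F|,|G|\le1$,
\[ \E_{y\in[L]}\sup_{w\in\mathcal T_L}\Big|A_L^w(F,G)(y)-\sum_{Q,B\le R}A_L^{w_{Q,B}}(F,G)(y)\Big|\lesssim(\log L)^{-2}. \]
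\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Assume $|f|,|g|\le1$, and write $\langle W,\ba\rangle_L:=\frac1L\sum_nW(n,n/L)\ba(n)$. If $F(m)=f(T^{am}\omega)$ and $G(m)=g(T^{bm}\omega)$, then $F(n+by)G(n+ay)=\ba_{T^{aby}\omega}(n)$. So both propositions transfer to $X$ by Calder\'on's principle \cite{C}. By the Borel-Cantelli lemma, almost every $\ba=\ba_\omega$ has two properties:
\[ \sum_{Q,B}m_{Q,B}<\infty,\qquad m_{Q,B}:=\sup_{R(L)\geq Q,B}\ \sup_{w\in\mathcal T_L}|\langle w_{Q,B},\ba\rangle_L|, \]
and
\[ \lim_L\sup_{w\in\mathcal T_L}\Big|\Big\langle w-\sum_{Q,B\le R}w_{Q,B},\ba\Big\rangle_L\Big|=0. \]
For fixed $Q_0,B_0$ we have
\[ \sum_{Q<Q_0,\ B\le B_0}w_{Q,B}(n,u)=\sum_{\den\lambda<Q_0}e(-\lambda n)W_\lambda(u), \]
where the $W_\lambda$ are bounded and equicontinuous, uniformly in $w$ and $L$. The pairing of this weight with $\ba$ is therefore $\sum_\lambda\hat\ba(\lambda)\int W_\lambda+o(1)$, uniformly in $w$. By \eqref{e:approxid}, the main term is $\langle w,\ba^{Q_0}\rangle_L+O(Q_0^2/B_0)$. Letting $B_0\to\infty$ and using Lemma \ref{l:TK},
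\[ \limsup_L\sup_{\phi\in\mathcal M}\Big|\frac1L\sum_n\zeta(n/L)\phi(n)(\ba-\ba^{Q_0})(n)\Big|\lesssim\sum_{Q\geq Q_0}\sum_Bm_{Q,B}. \]
The right side tends to zero as $Q_0\to\infty$.

Apply this to a countable set of $\zeta$ whose dyadic dilates span a dense subspace of $L^2(0,2)$. By Bessel's inequality, $\ba-\ba^{Q_0}$ has upper mean square at most $1$. So by Cauchy-Schwarz we may replace $\zeta$ with $\mathbf 1_{(0,t]}$, uniformly in $1\le t\le2$. Bessel's inequality also removes the restriction that $Q_0$ be dyadic.
\end{proof}

The rest of the paper is organized as follows:

In \S\ref{s:arith}, we expand $w_{Q,B}$ in characters and prove the single-scale estimate;

In \S\ref{s:multi}, we prove the multi-frequency estimate, and with it Proposition \ref{p:major};

In \S\ref{s:minor}, we prove Proposition \ref{p:minor}.

\subsection{Notation}
We write $e(t):=e^{2\pi it}$, $[N]:=\{1,\dots,N\}$ and $\T:=\R/\Z$. Averages are denoted by $\E$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. On $\Z$ we use counting measure, with $\hat F(\xi):=\sum_nF(n)e(-n\xi)$. The symbol $\mathcal C$ denotes complex conjugation. Our variation norm includes the supremum:
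\[ \mathcal V^r(x_L:L):=\sup_L|x_L|+\sup_{L_0<L_1<\dots}\Big(\sum_j|x_{L_j}-x_{L_{j-1}}|^r\Big)^{1/r}. \]

\subsubsection{Asymptotic Notation}
Both $U\lesssim V$ and $U=O(V)$ mean $|U|\le CV$, where $C$ may depend on $a,b$ and the fixed cut-offs. In a bound involving an exponent $\epsilon>0$ the constant may also depend on $\epsilon$, but the constant in an exponent $O(\epsilon)$ is absolute. The letters $c,C$ denote small and large positive constants, which may change between lines.

\section{Arithmetic Weights}\label{s:arith}

Below $\chi$ is a primitive Dirichlet character with conductor $q_\chi\geq1$. With $\boldsymbol\mu$ the M\"obius function, define
\[ S_{\chi,l}(n):=\sum_{d|(n,l)}d\,\boldsymbol\mu(l/d)\bar\chi(l/d)\chi(n/d),\qquad S_l^*(n):=\sum_{d|(n,l)}d, \]
so that $|S_{\chi,l}|\le S^*_l$. For $q=q_\chi l$, M\"obius inversion gives
\[ \sum_{j\in(\Z/q\Z)^\times}\bar\chi(j)e(jn/q)=\mathfrak g(\bar\chi)S_{\chi,l}(n), \]
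where the Gauss sum satisfies $|\mathfrak g(\bar\chi)|^2=q_\chi$. So $S_{\chi,l}$ involves only frequencies with denominator exactly $q$. By orthogonality of characters, with $\varphi$ Euler's function,
\begin{equation}\label{e:kernel}
\sum_{\den\lambda=q}e(\lambda(k-n))=\frac q{\varphi(q)}\sum_{q_\chi l=q}\frac1lS_{\chi,l}(n)\overline{S_{\chi,l}(k)}.
\end{equation}

\begin{definition}
Given a cut-off $\zeta_2\in C_c^\infty(1/2,8)$, let $\mathcal W_{Q,B}$ be the set of weights
\[ W(n,u)=\zeta_2(u)\sum_{l<2Q}\frac1l\int S_{\chi,l}(n)u^{it}\,d\gamma_l(\chi,t), \]
where each $\gamma_l$ is a complex measure of total variation at most $1$, supported where $Q\le q_\chi l<2Q$ and $t\in\operatorname{supp}\psi_B$.
\end{definition}

This class does not depend on the scale, and it captures our weights.

\begin{lemma}\label{l:class}
If $w\in\mathcal T_L$ and $Q,B\le R$, then $w_{Q,B}$ is $O(Q^\epsilon)$ times an element of $\mathcal W_{Q,B}$ with cut-off $\zeta_1$.
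\end{lemma}
\begin{proof}
Insert \eqref{e:kernel} into \eqref{e:wQB} and expand $\overline{S_{\chi,l}(k)}$. By the divisor bound it suffices to show that for each $d<2Q$
\[ \sum_{q_\chi<2Q}\int_{-2B}^{2B}\Big|\sum_k\frac{w(dk)}k\bar\chi(k)k^{-it}\Big|\,dt\lesssim1. \]
Since $P>2Q$, we have $k=pm$ with coefficient $\alpha_p\beta_{dm}$ and $m\approx L/dP$. Separate the variables in $\zeta(dpm/L)$ by Mellin inversion. The sum over $k$ then becomes a product of two Dirichlet polynomials, and we apply Cauchy-Schwarz. The hybrid large sieve \cite[Theorems 3 and 4]{G} states that
\[ \sum_{q_\chi\le Z}\int_{-2B}^{2B}\Big|\sum_nx_n\chi(n)n^{-it}\Big|^2dt\lesssim\sum_n(Z^2B+n)|x_n|^2, \]
and that if $x_n$ is supported on primes larger than $Z$, the factor $\log(Z/q_\chi)$ may be inserted on the left. The first form, with $Z=2Q$, bounds the mean square of the $m$-sum by $O(1)$. The second, with $Z=P^{1/4}$, bounds that of the $p$-sum by $O(\frac1{\log P}\sum_p\frac{\log^2P}p)=O(1)$.
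\end{proof}

Give $\mathbb A:=(\mathbb Q/\Z)\times\R$ the product of counting and Lebesgue measure. For $\kappa=(\lambda,s)\in\mathbb A$ put $\kappa_L:=\lambda+s/L\in\T$. Define $\hat W$ by $W(n,u)=\int_{\mathbb A}\hat W(\lambda,s)e(-\lambda n-su)$, so that
\[ W(n,n/L)=\int_{\mathbb A}\hat W(\kappa)e(-n\kappa_L)\,d\kappa. \]
Each $W\in\mathcal W_{Q,B}$ satisfies $|W(n,u)|\lesssim\log(2Q)\,\#\{d<2Q:d|n\}$. The divisor bound then gives, for every $p<\infty$,
\begin{equation}\label{e:size}
\|W\|_p:=\Big(\E_n\int|W(n,u)|^pdu\Big)^{1/p}\lesssim_pH^\epsilon,\qquad\Big(\frac1L\sum_n|W(n,n/L)|^2\Big)^{1/2}\lesssim H^\epsilon.
\end{equation}
Each derivative in $u$ costs $O(B)$, so for every $A$
\begin{equation}\label{e:decay}
|\hat W(\lambda,s)|\lesssim_AH(1+|s|/H)^{-A}\mathbf 1_{\den\lambda<2H}.
\end{equation}
For the single weight $e(-n\kappa_L)$, the average $A_L$ is, up to a phase, $1/L$ times a convolution of $F$ with a modulated reflection of $G$, evaluated at $(b-a)y$. So Plancherel's theorem and \eqref{e:decay} give
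\begin{equation}\label{e:crude}
\Big\|\sup_{W\in\mathcal W_{Q,B}}|A_L^W(F,G)|\Big\|_{\ell^2}\lesssim H^4L^{-1}\|\hat F\|_\infty\|G\|_2,
\end{equation}
and the same bound with the roles of $F$ and $G$ exchanged.

The next estimate plays the part that the maximal estimate for Weyl sums plays in \cite{Kr}.

\begin{proposition}\label{p:single}
There are $c,C_0>0$ so that for $L\geq H^{C_0}$
\[ \Big\|\sup_{W\in\mathcal W_{Q,B}}|A_L^W(F,G)|\Big\|_{\ell^1}\lesssim H^{-c}\|F\|_2\|G\|_2. \]
\end{proposition}

We linearize the supremum and use $TT^*$. In the next two lemmas $L$ need not be dyadic, and
\[ (h_1,h_2,h_3,h_4):=(0,-bh,-ak,-bh-ak). \]

\begin{lemma}\label{l:TT}
Let $w_y$, $y\in\Z$, be sequences supported in $[1,8L]$, and put
\[ \Box:=\sup_y\E_{|h|,|k|\le L}\Big|\frac1L\sum_nw_y(n)\overline{w_{y+h}(n+h_2)}\,\overline{w_{y+k}(n+h_3)}\,w_{y+h+k}(n+h_4)\Big|. \]
Then $\sum_y|A_L^{w_y}(F,G)(y)|\lesssim\Box^{1/4}\|F\|_2\|G\|_2$.
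\end{lemma}
\begin{proof}
Restrict $y$ to an interval of length at most $L$. The corresponding pieces of $F$ and $G$ have bounded overlap as the interval varies over a partition. Absorb phases into $w_y$. The sum is then a bilinear form in $F,G$, whose matrix $\mathsf K$ has the entry $w_y(n)/L$ at $(n+by,n+ay)$. The move $(y,n)\mapsto(y+h,n-bh)$ preserves the row, and $(y,n)\mapsto(y+k,n-ak)$ preserves the column. Thus $\|\mathsf K\|^4\le\operatorname{tr}\big((\mathsf K\mathsf K^*)^2\big)\lesssim\Box$.
\end{proof}

Suppose that $w_y(n)=S_y(n)\zeta_2(n/L)(n/L)^{it_y}$, where $|t_y|\le2B$, and $S_y$ has period and size $O(Q^2)$. Then the sum over $n$ in $\Box$ factors, up to an error $O(H^C/L)$, as a complete sum times an integral:
\begin{equation}\label{e:factor}
\Big(\E_n\prod_{i=1}^4S_i(n+h_i)\Big)\Big(\int\prod_{i=1}^4\zeta_2(u+h_i/L)(u+h_i/L)^{it_i}\,du\Big).
\end{equation}
Here we have absorbed the conjugations. The data $S_1,t_1$ depend only on $y$, while the other $S_i,t_i$ may depend on $h,k$.

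\begin{lemma}\label{l:char}
If $S_y=\chi_y$ is primitive with conductor in $[q_0,2Q]$, $t_y\in\operatorname{supp}\psi_B$, and $L\geq H^C$, then $\Box\lesssim(q_0B)^{-c}$.
\end{lemma}
\begin{proof}
Both factors in \eqref{e:factor} are $O(1)$. We show that on average over $h,k$ the first is $O(q_0^{-c})$ and the second is $O(B^{-c})$.

Let $q$ be the conductor of $\chi_1$, and $\Delta:=\prod_{i<j}(h_i-h_j)$. The complete sum is a product of local factors, each at most $1$. We claim that for $p^v\|q$ the local factor is
\begin{equation}\label{e:local}
O\big(p^{-v/9}\gcd(p^v,\Delta)^{1/3}\big).
\end{equation}
Discard the characters that are trivial at $p$, and let $p^V$, $V\geq v$, be the largest local conductor. If $V=1$, the claim is trivial when $p|\Delta$, and follows from Weil's bound $O(p^{-1/2})$ otherwise.

If $V\geq2$, let $j=\lfloor V/2\rfloor\geq v/3$. There are integers $x_i$ with $\chi_i(1+p^{V-j}z)=e(x_iz/p^j)$, and $p\nmid x_i$ whenever $\chi_i$ has local conductor $p^V$. Averaging over the shifts $n\mapsto n+p^{V-j}z$ restricts $n$ to the roots of
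\[ \sum_ix_i\prod_{i'\neq i}(n+h_{i'})\equiv0\pmod{p^j}. \]
This polynomial has degree at most $3$. Evaluating it at $n=-h_i$, where $p\nmid x_i$, shows that the $p$-part of its content divides $\Delta$. By the standard bound for polynomial congruences \cite{Ko}, its roots have density $O\big((p^j/\gcd(p^j,\Delta))^{-1/3}\big)$. This proves \eqref{e:local}.

Now $\Delta$ is a product of six non-zero linear forms in $(h,k)$, and $q$ does not depend on $(h,k)$. Outside a set of $(h,k)$ of density $O(q^{-1/40})$, each form has greatest common divisor at most $q^{1/36}$ with $q$. The complete sum is then $O(q^{-1/18+\epsilon})$.

For the integral we may assume $B\geq2$. On the support, the derivative of the phase is comparable in size to the cubic $\sum_it_i\prod_{i'\neq i}(u+h_{i'}/L)$, whose value at $u=0$ is $t_1h_2h_3h_4/L^3$. Outside a set of $(h,k)$ of density $O(B^{-1/6})$, this value has size $\gtrsim B^{1/2}$. The cubic then exceeds $B^{1/4}$ in size except on a set of measure $O(B^{-1/12})$. The rest of the support consists of $O(1)$ intervals, on which van der Corput's lemma gives $O(B^{-1/4})$.
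\end{proof}

\begin{proof}[Proof of Proposition \ref{p:single}]
At the cost of a factor $\log(2Q)$, restrict to $E\le l<2E$, so that $q_\chi\approx Q/E$.

Suppose first that $E\le Q^{3/4}$ or $B\geq Q$, so that $QB/E\gtrsim H^{1/4}$. Expand $S_{\chi,l}$. By the divisor bound it suffices to treat, for a fixed $d<2Q$, the supremum over $\chi,t$ of the weights $d\mathbf 1_{d|n}\chi(n/d)\zeta_2(u)u^{it}$. On each residue class of $y$ modulo $d$, the substitution $n=dn'$ turns this into the situation of Lemma \ref{l:char} at scale $L/d$. Lemma \ref{l:TT} and Cauchy-Schwarz over the classes give the bound $(QB/E)^{-c}$.

Now suppose that $E>Q^{3/4}$ and $B<Q$. Apply Lemma \ref{l:TT} to the whole weight, and expand $\Box$ as a sum over $l_1,\dots,l_4$, with coefficients $O(E^{-4})$, of averages of terms \eqref{e:factor}. The complete sum vanishes if some prime divides exactly one of the moduli $q_{\chi_i}l_i$. So $l_1l_2l_3l_4$ must divide a squarefull number below $(2Q)^4$, which leaves $O(Q^{2+\epsilon})$ tuples, whatever the characters are. For each tuple,
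\[ \E_{h,k}\E_n\prod_{i=1}^4S^*_{l_i}(n+h_i)\le\|S^*_{l_4}\|_\infty\,\E_{h,k}\E_n\prod_{i=1}^3S^*_{l_i}(n+h_i)\lesssim E^{1+\epsilon}. \]
Thus $\Box\lesssim Q^{2+\epsilon}E^{-3}\le Q^{-1/4+\epsilon}$, and $Q\geq H^{1/2}$.
\end{proof}

\section{The Multi-Frequency Estimate}\label{s:multi}

By Lemma \ref{l:class}, Proposition \ref{p:major} is a consequence of the following.

\begin{proposition}\label{p:multi}
Let $|F|,|G|\le1$, and let $Y$ be a power of two. For all but $O(H^{-c}Y)$ points $y\in[Y]$,
\[ \sup_{H^{C_0}\le L\le Y}\ \sup_{W\in\mathcal W_{Q,B}}|A_L^W(F,G)(y)|\lesssim H^{-c}. \]
\end{proposition}

\subsection{Preliminaries}
We may assume that $H$ is large, and that $F,G$ are supported in $[-CY,CY]$. Fix an even function $\varrho$, positive on $[1/2,8]$, with $\hat\varrho$ smooth and supported in $[-1,1]$, and normalized so that $\frac1L\sum_n|\varrho(n/L)|\le1$. After changing $\zeta_2$, it suffices to treat the weights $\varrho(u)^2W(n,u)$ with $W\in\mathcal W:=\mathcal W_{Q,B}$. Put
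\[ F_{L,y}(n):=\varrho(n/L)F(n+by),\qquad G_{L,y}(n):=\varrho(n/L)G(n+ay), \]
so that the average to be estimated is $A_L^W(F_{L,y},G_{L,y})(0)$. When $y$ is fixed we write
\[ c_L(\theta):=L^{-1}\widehat{F_{L,y}}(\theta),\qquad d_L(\theta):=L^{-1}\widehat{G_{L,y}}(-\theta). \]
These functions are bounded by $1$, and $L\int(|c_L|^2+|d_L|^2)\lesssim1$.

The variational Carleson theorem \cite[Theorem 1.2]{O+} states that for $r>2$ and $r'<p<\infty$, the $r$-variation in $\tau$ of $\int_{-\infty}^\tau\hat h(\xi)e(x\xi)d\xi$ has $L^p(dx)$ norm $O_{p,r}(\|h\|_{L^p(\R)})$. We encode it in a measure on $\T$.

\begin{lemma}\label{l:control}
Let $2<r<3$. There are finite measures $\nu=\nu_y$ on $\T$, with $\E_{y\in[Y]}\nu_y(\T)\lesssim_r1$, so that for all $\theta,\xi\in\T$, $|s|\le2$ and $L,L_*\geq8$,
\begin{align}
|c_L(\theta)|^r&\lesssim\nu(\theta+[-1,1]/L),\label{e:c1}\\
\mathcal V^r\big(c_L(\xi+s/L):L\geq L_*\big)^r&\lesssim\nu(\xi+[-3,3]/L_*),\label{e:c2}
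\end{align}
and likewise for $d_L$.
\end{lemma}
\begin{proof}
Let $\mathcal S_x(\tau):=\int_0^\tau\hat F(\xi)e(x\xi)d\xi$. We claim that
\[ \sum_{x\in\Z}\mathcal V^r(\mathcal S_x(\tau):0\le\tau\le1)^r\lesssim_r\|F\|_r^r. \]
Apply the theorem, with $p=r$, to $h=\sum_mF(m)h_0(\cdot-m)$, where $h_0$ is Schwartz and $\hat h_0=1$ on $[0,1]$. This controls the same variation on average over the real points $x+t$, $0\le t\le1$. The extra factor $e(t\xi)$ is removed by an integration by parts, which proves the claim.

The $r$-th power of the variation of $\mathcal S:=\mathcal S_{by}$ on an interval is superadditive in the interval. So the Stieltjes measure $\nu$ of its value on $[0,\tau]$ satisfies $|\mathcal S(\tau')-\mathcal S(\tau)|^r\lesssim\nu([\tau,\tau'])$ on every arc. By Poisson summation and an integration by parts,
\[ c_L(\xi+s/L)=-\int_{-1}^1\hat\varrho{\,}'(s')\big(\mathcal S(\xi+(s+s')/L)-\mathcal S(\xi)\big)\,ds'. \]
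Taking $s=0$ gives \eqref{e:c1}. For fixed $s'$ the point $\xi+(s+s')/L$ moves monotonically with $L$, which gives \eqref{e:c2}. Finally, add to $\nu$ the reflection of the corresponding measure for $G$.
\end{proof}

As in Bourgain's proof of Theorem \ref{t:B}, we sort the local Fourier coefficients by size. Write $z=\sum_\sigma\Gamma_\sigma(z)$ for $|z|\le1$, where $\sigma\le1$ is dyadic, $\Gamma_\sigma(z)=z\psi(|z|/\sigma)$, and $\psi\in C_c^\infty[1/2,2]$. Define $F^\sigma_{L,y}$ by applying $\Gamma_\sigma$ to $c_L$, and set
\[ E_L^W(y):=A_L^W(F^\sigma_{L,y},G_{L,y})(0),\qquad K:=H/\sigma. \]
It suffices to prove, for each $\sigma$, that
\begin{equation}\label{e:goal}
\#\Big\{y\in[Y]:\sup_L\sup_{W\in\mathcal W}|E_L^W(y)|>CK^{-c}\Big\}\lesssim K^{-c}Y,
\end{equation}
since both $K^{-c}$ terms sum over $\sigma$ to $O(H^{-c})$.

The bounds of Proposition \ref{p:single} and \eqref{e:crude} will combine through the inequality
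\[ \min\{H^{-c},H^4\sigma\}\le K^{-c_1}, \]
valid for some $0<c_1<1$. Let $\eta\approx K^{-c_1/10}$ be a power of two, and let $\epsilon$ be small in terms of $c_1$.

The map $F_{L,y}\mapsto F^\sigma_{L,y}$ is Lipschitz on $\ell^2$ and commutes with translations. For $|z|\le\eta^2L$ we have
\[ \|F_{L,y+z}-F_{L,y}(\cdot+bz)\|_2\lesssim\eta^2L^{1/2},\qquad\|G_{L,y+z}-G_{L,y}(\cdot+az)\|_\infty\lesssim\eta^2. \]
So by \eqref{e:size} and Cauchy-Schwarz we may \emph{freeze} the coefficients at $y$:
\begin{equation}\label{e:freeze}
E_L^W(y+z)=A_L^W(F^\sigma_{L,y},G_{L,y})(z)+O(\eta^2K^\epsilon),\qquad|z|\le\eta^2L.
\end{equation}

Let $\mathcal D_L$ be the partition of $[Y]$ into dyadic intervals of length $\max\{1,\eta^2L\}$. For $I\in\mathcal D_L$ put
\[ \Omega_{I,L}:=\{y\in I:\sup_W|E_L^W(y)|>\eta\}. \]
Freeze at a point $y$ of $I$. The functions $F^\sigma_{L,y}$ and $G_{L,y}$ have $\ell^2$ norm $O(L^{1/2})$, and the Fourier transform of the first is $O(\sigma L)$. By Proposition \ref{p:single} and \eqref{e:crude}, the supremum over $W$ of the frozen average has mean $O(\eta^{-2}K^{-c_1})$ on $I$. Hence
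\begin{equation}\label{e:Omega}
|\Omega_{I,L}|\lesssim\eta^{-3}K^{-c_1}|I|.
\end{equation}

\subsection{Counting Jumps}
The following lemma will allow us to use \eqref{e:Omega} at only a few scales above each point.

\begin{lemma}\label{l:jump}
There are $r\in(2,3)$ and $C_1$, depending only on $\epsilon$, with the following property. Suppose that $\nu_y(\T)\le K^\epsilon$, that $L_0>\dots>L_J\geq K^{C_1}$, and that for $1\le j\le J$ there are $|z_j|\le\eta^2L_j$ and $W_j\in\mathcal W$ with
\[ |E^{W_j}_{L_j}(y+z_j)-E^{W_j}_{L_{j-1}}(y+z_j)|>\eta. \]
Then $J\lesssim\eta^{-3}K^{O(\epsilon)}$.
\end{lemma}

\begin{proof}
Let $k:=\lceil1/\epsilon\rceil$, and for $0\le i\le2k$ put
\[ K_i:=(2K)^{2^{i+1}},\qquad\mathcal B_i:=\{(\lambda,s)\in\mathbb A:\den\lambda\le K_i,\ |s|\le K_i\}. \]
Then $\mathcal B_i+\mathcal B_i\subset\mathcal B_{i+1}$. Choose $C_1$ so that $\kappa\mapsto\kappa_L$ is injective on $\mathcal B_{2k}$ for $L\geq K^{C_1}$. Choose $r$ so close to $2$ that $|\mathcal B_{2k}|^{r-2}\le K^\epsilon$. Below, $L$ ranges over $L_0,\dots,L_J$.

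\emph{Clustering.} We use a form of the ball-growing argument for graph decompositions, see \cite{LS}. Set
\[ \nu_i(L,\theta):=\nu(\{\theta+\kappa_L:\kappa\in\mathcal B_i\}). \]
If $\Gamma_\sigma(c_L(\theta))\neq0$, then \eqref{e:c1} gives $K^{-3}\lesssim\nu_0\le\dots\le\nu_{2k}\le K$. Sort these pairs $(L,\theta)$ into the $O(\log K)^{2k+1}$ classes
\[ \mathcal E_{\vec\tau}:=\{(L,\theta):\tau_{i'}\le\nu_{i'}(L,\theta)<2\tau_{i'},\ 0\le i'\le2k\}, \]
where the $\tau_{i'}$ are dyadic. For each class, pigeonholing gives $i=i(\vec\tau)\le2k-2$ with
\begin{equation}\label{e:growth}
\tau_{i+2}\lesssim K^{4\epsilon}\tau_i.
\end{equation}
By Fubini's theorem, whenever $h$ is supported where $\nu_i(L,\cdot)>0$,
\begin{equation}\label{e:fubini}
L\int_\T h(\theta)\,d\theta=\int_\T\int_{\mathcal B_i}\frac{h(\xi+\kappa_L)}{\nu_i(L,\xi+\kappa_L)}\,d\kappa\,d\nu(\xi).
\end{equation}

For fixed $\xi$ and $\vec\tau$ define functions on $\mathbb A$ by
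\begin{align*}
U_L(\kappa)&:=\mathbf 1_{\mathcal B_i}(\kappa)\Big(\frac{\tau_i}{\nu_i}\mathbf 1_{\mathcal E_{\vec\tau}}\Big)(L,\xi+\kappa_L)\,\Gamma_\sigma\big(c_L(\xi+\kappa_L)\big),\\
V_L(\kappa)&:=\mathbf 1_{\mathcal B_{i+1}}(\kappa)\,\mathbf 1_{L\geq L_*}\,d_L(\xi+\kappa_L).
\end{align*}
Here $L_*$ is the least scale at which $U_L\not\equiv0$; if there is none, take $V_L=0$. Write
\[ U_L^z(\kappa):=e(bz\kappa_L)U_L(\kappa),\qquad V_L^z(\kappa):=e(-az\kappa_L)V_L(\kappa), \]
and
\[ \mathsf B^W(U,V):=\iint\hat W(\kappa-\kappa')U(\kappa)V(\kappa')\,d\kappa\,d\kappa'. \]
By Fourier inversion, the frozen average $A_L^W(F^\sigma_{L,y},G_{L,y})(z)$ equals
\[ \int_{\mathbb A}\hat W(\kappa)\,L\int_\T\Gamma_\sigma(c_L(\theta))\,d_L(\theta-\kappa_L)\,e\big(bz\theta-az(\theta-\kappa_L)\big)\,d\theta\,d\kappa. \]
Split this according to the class of $(L,\theta)$ and apply \eqref{e:fubini}. We obtain
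\begin{equation}\label{e:rep}
\sum_{\vec\tau}\tau_i^{-1}\int e((b-a)z\xi)\,\mathsf B^W(U_L^z,V_L^z)\,d\nu(\xi)+O(K^{-10}).
\end{equation}
The error comes from restricting $V_L$ to $\mathcal B_{i+1}$. This only removes terms in which the argument of $\hat W$ lies outside $\mathcal B_0$. Those terms are $O(K^{-10})$ in total, by \eqref{e:decay} and the bound $L\int|c_L(\theta)d_L(\theta-\kappa_L)|d\theta\lesssim1$.

Let $1/p+2/r=1$. For $U,V$ supported in $\mathcal B_{2k}$, the inequalities of H\"older and Hausdorff-Young, together with \eqref{e:size}, give
\begin{equation}\label{e:HY}
|\mathsf B^W(U,V)|\le\|W\|_p\|U\|_{r'}\|V\|_{r'}\lesssim K^{2\epsilon}\|U\|_r\|V\|_r.
\end{equation}

\emph{Variation.} Let $\mathsf m:=(\tau_{i+2}\log K)^{1/r}$. We claim that for $Z=U$ and $Z=V$,
\begin{equation}\label{e:var}
\int_{|s|\le2}\mathcal V^r(Z_L(\kappa):L)^r\,d\kappa+\int_{|s|>2}\sum_L|Z_L(\kappa)|^r\,d\kappa\lesssim\mathsf m^r,\qquad\kappa=(\lambda,s).
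\end{equation}
There is $\kappa^*\in\mathcal B_i$ with $(L_*,\xi+\kappa^*_{L_*})\in\mathcal E_{\vec\tau}$, and $\mathcal B_{i+1}+\mathcal B_0\subset\kappa^*+\mathcal B_{i+2}$. Hence the disjoint arcs
\[ \xi+\lambda+[-K_{i+1}-1,K_{i+1}+1]/L_*,\qquad\den\lambda\le K_{i+1}, \]
have total $\nu$-measure at most $2\tau_{i+2}$.

If $|s|\le2$, each $\nu_{i'}(L,\xi+\kappa_L)$ is the measure of a set that shrinks as $L$ grows. So $\frac{\tau_i}{\nu_i}\mathbf 1_{\mathcal E_{\vec\tau}}$ has total variation $O(1)$ in $L$. Since $\Gamma_\sigma$ is Lipschitz, \eqref{e:c2} bounds the first integral by $O(\tau_{i+2})$.

For the second integral use \eqref{e:c1}. Fix $\lambda$ and a point of $\T$. The set of $s$ with $2<|s|\le K_{i+1}$ for which that point lies in $\xi+\lambda+[s-1,s+1]/L$ has measure at most $2$, and it is empty for all but $O(\log K)$ dyadic $L$. This proves \eqref{e:var}.

\emph{Conclusion.} For $|s|\le2$, the modulations by $z_j$ at the scales $L_j$ and $L_{j-1}$ differ by $O(\eta^2)$. For $|s|>2$ we bound the two scales separately. So \eqref{e:var} provides numbers $D_j=D_j(\xi,\vec\tau)$ with
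\[ \|Z_L\|_r\lesssim\mathsf m,\qquad\|Z^{z_j}_{L_j}-Z^{z_j}_{L_{j-1}}\|_r\le D_j+O(\eta^2\mathsf m),\qquad\sum_jD_j^r\lesssim\mathsf m^r. \]
By \eqref{e:growth}, the bound $\tau_{i+2}\gtrsim K^{-3}$, and the choice of $r$,
\[ \sum_{\vec\tau}\tau_i^{-1}\mathsf m^2\nu(\T)\lesssim K^{O(\epsilon)}. \]
Combining \eqref{e:freeze}, \eqref{e:rep} and \eqref{e:HY}, we find that for each $j$
\[ \eta\lesssim K^{2\epsilon}\sum_{\vec\tau}\tau_i^{-1}\int\mathsf mD_j\,d\nu(\xi)+\eta^2K^{O(\epsilon)}. \]
The last term may be absorbed into the left side. Taking the $\ell^r$ norm in $j$ and using Minkowski's inequality gives $\eta J^{1/r}\lesssim K^{O(\epsilon)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:multi}]
We verify \eqref{e:goal}. There are $O(\log K)$ scales $L<K^{C_1}$, and \eqref{e:Omega} disposes of them.

For the other scales we select intervals, starting from the top. Select all intervals of the largest scale. Given $I\in\mathcal D_L$, let $L'$ be the scale of the smallest selected interval strictly containing $I$. Select $I$ if
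\[ |E_L^W(y')-E_{L'}^W(y')|>\eta\quad\text{for some }y'\in I,\ W\in\mathcal W. \]

Call $y$ \emph{bad} if $\nu_y(\T)>K^\epsilon$, and call an interval \emph{poor} if at least half of its points are bad. By Lemma \ref{l:control}, the poor intervals cover $O(K^{-\epsilon}Y)$ points. By Lemma \ref{l:jump}, a point that is not bad lies in $O(\eta^{-3}K^{O(\epsilon)})$ selected intervals. So the selected intervals that are not poor have total length $O(\eta^{-3}K^{O(\epsilon)}Y)$. By \eqref{e:Omega}, their sets $\Omega_{I,L}$ have total size
\[ O\big(\eta^{-6}K^{O(\epsilon)-c_1}Y\big)=O(K^{-c_1/3}Y). \]
If $y$ avoids these sets and all poor intervals, then $|E_L^W(y)|\le2\eta$ for every remaining $L$ and every $W$, by construction.
\end{proof}

\section{Minor Arcs}\label{s:minor}

In this section $L$ is fixed and large. We write $U\lessapprox V$ for $U\le\exp((\log\log L)^{O(1)})V$. Any fixed positive power of $R$ dominates such a factor. The heart of the matter is the following estimate.

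\begin{proposition}\label{p:unif}
Fix $c>0$. Suppose that $F,G$ have $\ell^2$ norm $O(L^{1/2})$ and $\ell^\infty$ norm at most $R$, and that $\|\hat F\|_\infty\le R^{-c}L$. Then
\[ \E_{y\in[L]}\sup_{w\in\mathcal T_L}|A_L^w(F,G)(y)|\lesssim(\log L)^{-2}. \]
\end{proposition}

\subsection{Preliminaries}
For a given $P$ put $M:=4L/P$. Vinogradov's lemma \cite[Lemma 3.2]{GT} implies that for $P^{-1/4}\le\eta\le1/2$,
\begin{equation}\label{e:vino}
\frac1P\sum_{|j|\le2P}\min\Big\{1,\frac1{M\|j\xi\|}\Big\}\lesssim\eta\quad\text{unless }\|q\xi\|\le\frac{\eta^{-C}}L\text{ for some }1\le q\le\eta^{-C}.
\end{equation}

For a measure $\pi$ on $\Z$ let $h\sim\pi$ denote a sample. The box norms are defined by
\[ \|F\|_{\pi_1,\dots,\pi_k}^{2^k}:=\frac1L\sum_x\E_{h_j^0,h_j^1\sim\pi_j}\prod_{\varepsilon\in\{0,1\}^k}\mathcal C^{|\varepsilon|}F\Big(x+\sum_jh_j^{\varepsilon_j}\Big). \]
We use the following concatenation theorem \cite[Corollary 6.4]{KKL}, in the form given in \cite[Lemma 5.5]{GS}. Let $F$ be $1$-bounded and let $\pi_{i,j}$ be symmetric probability measures, all supported in $[-CL,CL]$. If $\E_i\|F\|_{\pi_{i,1},\dots,\pi_{i,4}}\geq\delta$, then for some $t=O(1)$
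\begin{equation}\label{e:concat}
\E_{i_1,\dots,i_t}\|F\|_{(\pi_{i_k,j}*\pi_{i_{k'},j})_{j\le4,\ k<k'}}\gtrsim\delta^{O(1)}.
\end{equation}

We follow \cite{Le} for the terminology of nilsequences $\Phi(\sg(n)\Gamma)$ on $\sG/\Gamma$. In particular, $\sG_{(s)}$ is the $s$-th term of the lower central series. Call a nilsequence \emph{tame} if it has degree $O(1)$ and dimension $(\log\log L)^{O(1)}$, and its complexity and Lipschitz norm are $\lessapprox1$. Call a real polynomial \emph{smooth} on $\prod_i[N_i]$ if, for some integer $1\le q\lessapprox1$, each coefficient $x_{\vec j}$ with $\vec j\neq0$ satisfies $\|qx_{\vec j}\|\lessapprox\vec N^{-\vec j}$. We need four facts.
\begin{itemize}
\item[(N1)] \cite[Theorem 1.2]{LSS} A $1$-bounded function on $[-CL,CL]$ whose normalized $U^{k+1}$ norm is $\gtrapprox1$ has correlation $\gtrapprox1$ with a tame nilsequence of degree $k$.
\item[(N2)] \cite[Appendix A]{Le} Up to any prescribed uniform error $\gtrapprox1$, a tame nilsequence of step at most $s$ is a sum of $\lessapprox1$ tame nilsequences on the same nilmanifold, each having a $\sG_{(s)}$-vertical frequency of size $\lessapprox1$.
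\item[(N3)] \cite[Theorem 4]{Le} Suppose that a tame nilsequence of step $s$ in $O(1)$ variables has a non-zero $\sG_{(s)}$-vertical frequency $\xi$ of size $\lessapprox1$, and has mean of size $\gtrapprox1$ on a box with sides at least $R$. Then there are at most $\dim\sG$ horizontal characters $\eta$ of size $\lessapprox1$, with each $\eta\circ\sg$ smooth on the box, so that $\xi([x^1,\dots,x^s])=0$ for all $x^1,\dots,x^s$ in their common kernel.
\item[(N4)] \cite[Lemma A.1]{Le} Take $O(\dim\sG)$ horizontal characters $\eta$ of size $\lessapprox1$, with each $\eta\circ\sg$ smooth on $[L]$, and with common kernel $\sG'$. Then $\sg=\varepsilon\sg'\gamma$, where $\sg'$ takes values in $\sG'$, $\varepsilon$ is smooth, and $\gamma$ is rational, all with parameters $\lessapprox1$.
\end{itemize}
In (N4), the interval $[-CL,CL]$ splits into $\lessapprox1$ progressions on which $\varepsilon$ is almost constant and $\gamma\Gamma$ is constant. On each of them $\Phi(\sg(n)\Gamma)$ agrees, up to any prescribed error $\gtrapprox1$, with a tame nilsequence on the normal subgroup $\sG'$. If the vertical frequency of $\Phi$ vanishes on $\sG'_{(s)}$, this descends to a tame nilsequence on $\sG'/\sG'_{(s)}$, which has step at most $s-1$. The complexity bounds for these subgroups and quotients are in \cite[Appendix B]{Le}.

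\subsection{The Inverse Theorem}
Suppose that Proposition \ref{p:unif} fails. After pigeonholing in $P$, there are weights $w_y\in\mathcal T_L$, all with the same $P$, for which the form
\[ \Lambda(F,G):=\E_{y\in[L]}A_L^{w_y}(F,G)(y) \]
satisfies $|\Lambda(F,G)|\gtrapprox1$. Fix these weights.

Call $F$ \emph{admissible} if $\E_{|n|\le CL}|F(n)|^2\lessapprox1$. If $F$ is admissible, then
\begin{equation}\label{e:dual}
\Lambda(F,G)=\frac1L\sum_nG(n)D(n),\qquad|D|\lessapprox\mathbf 1_{[-CL,CL]},
\end{equation}
since $|w_y|\lesssim\log L$. The same holds with the two slots exchanged.

Write $\Psi(y,n):=F(n+by)G(n+ay)$. Separating the variables in $\zeta$ by Mellin inversion, we see that $|\Lambda(F,G)|\gtrapprox1$ implies
\begin{equation}\label{e:II}
\E_{y\in[L]}\Big|\E_{p\in[2P],\,m\in[M]}\alpha_y(p)\beta_y(m)\Psi(y,pm)\Big|\gtrapprox1
\end{equation}
for some $1$-bounded $\alpha_y,\beta_y$, with $\alpha_y$ supported on primes.

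\begin{lemma}\label{l:gowers}
There is $k=O(1)$ so that if $F,G$ are $1$-bounded and $|\Lambda(F,G)|\gtrapprox1$, then both have $U^{k+1}$ norm $\gtrapprox1$ on $[-CL,CL]$.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $F$, which we restrict to $[-CL,CL]$. Cauchy-Schwarz in \eqref{e:II} gives
\[ \E_{p,p'\in[2P]}\E_y\big|\E_m\Psi(y,pm)\overline{\Psi(y,p'm)}\big|\gtrapprox1. \]
Besides $by+pm$, this involves the four linear forms $y$, $ay+pm$, $by+p'm$ and $ay+p'm$ in $(y,m)$. They vanish on the vectors $(0,1)$, $(p,-a)$, $(p',-b)$ and $(p',-a)$ respectively. On these vectors $by+pm$ takes the values
\[ c_1=p,\qquad c_2=(b-a)p,\qquad c_3=b(p'-p),\qquad c_4=bp'-ap. \]
Shift $(y,m)$ by multiples of size at most $M'$ of these four vectors, where $M'/M\gtrapprox1$ is small. This costs $O(M'/M)$. Four applications of Cauchy-Schwarz then give $\E_{p,p'}\|F\|_{\pi_1,\dots,\pi_4}\gtrapprox1$, with $\pi_j$ uniform on $c_j\cdot[-M',M']$. Apply \eqref{e:concat}.

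Let $c,c'$ be independent samples of one of the non-zero linear forms $c_j(p,p')$. With probability $1-O(1/A)$ we have $|c|\geq P/A$ and $\gcd(c,c')\le A$. As $M'\geq P$, the convolution of the two corresponding measures is then $O(A^2/PM')$ pointwise. Taking $A\lessapprox1$ large, we find $k=O(1)$ probability measures, each $\lessapprox1/L$ pointwise, for which the box norm of $F$ is $\gtrapprox1$. Writing $\Delta_tF:=F\cdot\overline{F(\cdot+t)}$, we conclude that
\[ \E_{|t_1|,\dots,|t_k|\le CL}\Big|\frac1L\sum_x\Delta_{t_1}\cdots\Delta_{t_k}F(x)\Big|\gtrapprox1. \]
One more application of Cauchy-Schwarz finishes the proof.
\end{proof}

The next lemma uses the ``stashing'' technique of Manners, as applied in \cite{AS}.

\begin{lemma}\label{l:stash}
If $F,G$ are admissible and $|\Lambda(F,G)|\gtrapprox1$, then $|\Lambda(F,e(\theta\,\cdot))|\gtrapprox1$ for some $\theta\in\T$.
\end{lemma}
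\begin{proof}
Let $(*_s)$ be the following statement: whenever $F,G$ are admissible and $|\Lambda(F,G)|\gtrapprox1$, either one of them may be replaced by a tame nilsequence of step at most $s$, with the form remaining $\gtrapprox1$. By (N2) and \eqref{e:dual}, we may then assume that this nilsequence has a vertical frequency.

\emph{The statement $(*_k)$.} By \eqref{e:dual} and Cauchy-Schwarz, $|\Lambda(F,\bar D)|\gtrapprox1$. Truncate $F$ at a large height $A\lessapprox1$. The discarded part has mean $\lessapprox1/A$, so it is negligible by \eqref{e:dual}. Lemma \ref{l:gowers} and (N1) now show that $D$ correlates with a tame nilsequence of degree $k$. As $D$ was formed from the original $F$, this is $(*_k)$ for the second slot. The first slot is symmetric.

\emph{Reducing the step.} Assume $(*_s)$ with $s\geq2$. Replace $G$ by $G_2=\Phi_2(\sg_2\Gamma_2)$, with vertical frequency $\xi_2$, so that
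\begin{equation}\label{e:keep}
|\Lambda(F,G_2)|\gtrapprox1.
\end{equation}
Then replace $F$ by $G_1=\Phi_1(\sg_1\Gamma_1)$, with vertical frequency $\xi_1$. Let $\sG:=\sG_1\times\sG_2$ and $\sg:=(\sg_1,\sg_2)$. We claim that there are horizontal characters of $\sG$ as in (N4), such that $\xi_2$ vanishes on $\sG'_{(s)}$.

If $\xi_2=0$ there is nothing to prove. Otherwise, two applications of Cauchy-Schwarz to \eqref{e:II}, for the pair $(G_1,G_2)$, give
\begin{equation}\label{e:4cycle}
\E_{y,p_0,p_1,m_0,m_1}\prod_{i,j\in\{0,1\}}\mathcal C^{i+j}\Psi(y,p_im_j)\gtrapprox1.
\end{equation}
This is the mean of a tame nilsequence on $\sG^4$, so (N3) applies. Write each resulting character as $(\eta^{ij})_{i,j}$ with $\eta^{ij}=(\eta_1^{ij},\eta_2^{ij})$, and expand
\[ \eta_t^{ij}(\sg_t(n))=\sum_lx^{ij}_{t,l}n^l,\qquad t=1,2. \]
Then the polynomial
\[ \sum_{i,j}\sum_l\Big(x^{ij}_{1,l}(by+p_im_j)^l+x^{ij}_{2,l}(ay+p_im_j)^l\Big) \]
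is smooth on the box, and $PM\approx L$.

For $l\geq2$, the coefficients of $(p_im_j)^l$ and $y(p_im_j)^{l-1}$ are $x^{ij}_{1,l}+x^{ij}_{2,l}$ and $l(bx^{ij}_{1,l}+ax^{ij}_{2,l})$. Since $a\neq b$, each monomial $x^{ij}_{t,l}n^l$ with $l\geq2$ is smooth on $[L]$. For $l=1$, the coefficients of $p_im_j$ and $y$ are $x^{ij}_{1,1}+x^{ij}_{2,1}$ and $\sum_{i,j}(bx^{ij}_{1,1}+ax^{ij}_{2,1})$. It follows that the horizontal characters
\[ \eta^{ij}\quad(i,j\in\{0,1\}),\qquad\sum_{i,j}(b\eta_1^{ij},a\eta_2^{ij}) \]
of $\sG$ are all smooth along $\sg$ on $[L]$. Let $\sG'$ be their common kernel, as $(\eta^{ij})$ runs over the characters from (N3).

If $x=(x_1,x_2)\in\sG'$, then both $(x,1,1,1)$ and the diagonal element with four entries $(x_1^b,x_2^a)$ lie in the common kernel in $\sG^4$. Given $x^1,\dots,x^s\in\sG'$, put $\Xi_t:=\xi_t([x^1_t,\dots,x^s_t])$. Using elements of the first kind in all $s$ places of the commutator gives $\Xi_1+\Xi_2=0$. Using the second kind in the first place only gives $b\Xi_1+a\Xi_2=0$, because $s\geq2$ and the commutator is multilinear. So $\Xi_2=0$, which proves the claim.

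By (N4), $G_2$ is uniformly close, on each of $\lessapprox1$ progressions, to a tame nilsequence of step at most $s-1$. Insert this in \eqref{e:keep} and pigeonhole to one progression. Its indicator has Fourier transform of $L^1$ norm $O(\log L)$, so it may be replaced by a linear phase. We absorb that phase into the nilsequence. This proves $(*_{s-1})$ for the second slot, and the first is symmetric.

\emph{The abelian case.} By $(*_1)$ and (N2), we may take $G_1,G_2$ above to be polynomial phases. Apply (N3), with $s=1$ and the group $\R$, to \eqref{e:4cycle}. The same comparison of coefficients shows that the non-linear part of the phase of $G_2$ is smooth on $[L]$. So $G_2$ is uniformly close to a multiple of a linear phase on each of $\lessapprox1$ progressions. We conclude from \eqref{e:keep} as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unif}]
Apply Lemma \ref{l:stash}. Since $n+ay=(n+by)+(a-b)y$, we may absorb the phase into $F$ and $\alpha_y$; this does not affect the hypotheses on $F$. By \eqref{e:II} and Cauchy-Schwarz,
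\begin{equation}\label{e:lin}
\frac1{P^2L}\sum_{p,p'}\sum_{x\in\Z}\big|\E_{m\in[M]}F(x+pm)\overline{F(x+p'm)}\big|^2\gtrapprox1,
\end{equation}
where $p,p'\le2P$ are primes. Expand the square, with the two values of $m$ differing by $t$. By Plancherel's theorem the sum over $x$ is at most
\[ \frac1M\sum_{|t|<M}\int|\widehat{\Delta_{pt}F}(\xi)|\,|\widehat{\Delta_{p't}F}(\xi)|\min\Big\{1,\frac1{M\|(p'-p)\xi\|}\Big\}\,d\xi. \]
By symmetry in $p,p'$, we may replace the product by $|\widehat{\Delta_{pt}F}|^2$. Now sum over $p'$ using \eqref{e:vino}, with $\eta=R^{-c'}$. The exceptional set $\mathfrak M$ there has measure $O(\eta^{-C}/L)$. The left side of \eqref{e:lin} is therefore
\[ \lesssim\frac1{L^2}\sum_p\sum_{|t|<M}\int(\eta+\mathbf 1_{\mathfrak M})|\widehat{\Delta_{pt}F}|^2. \]
The terms with $t=0$ contribute $O(PR^2/L)$. Each non-zero integer equals $pt$ in $O(\log L)$ ways. Moreover
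\[ \sum_s\|\Delta_sF\|_2^2=\|F\|_2^4,\qquad\sum_s|\widehat{\Delta_sF}(\xi)|^2\le\|\hat F\|_\infty^2\|F\|_2^2. \]
So the other terms contribute $O\big((\eta+\eta^{-C}R^{-2c})\log L\big)$. For small $c'$ the total is at most a negative power of $R$, contradicting \eqref{e:lin}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:minor}]
Regard $w_{Q,B}$ as the sequence $w_{Q,B}(n,n/L)$, and put $w^{\mathrm{maj}}:=\sum_{Q,B\le R}w_{Q,B}$. We first check that, uniformly in $w\in\mathcal T_L$,
\begin{equation}\label{e:fourier}
\|\hat w-\widehat{w^{\mathrm{maj}}}\|_\infty\lesssim R^{-c_2}L
\end{equation}
for some $0<c_2<1$.

Suppose that $\theta=-\lambda+\beta/L$ with $\den\lambda,|\beta|\le R^{1/2}$. By \eqref{e:decay}, the other fractions in \eqref{e:wQB} contribute negligibly to $\widehat{w^{\mathrm{maj}}}(\theta)$. Replacing the sum over $n$ by an integral and using \eqref{e:approxid} gives $\widehat{w^{\mathrm{maj}}}(\theta)=\hat w(\theta)+O(R^{-1/2}L)$.

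For all other $\theta$, Cauchy-Schwarz in $m$ and \eqref{e:vino} give $\hat w(\theta)=O(R^{-c}L)$. For such $\theta$, the pieces with $H\le R^{1/4}$ contribute $O(L/R)$, by \eqref{e:decay} and Poisson summation. For the remaining pieces, test Proposition \ref{p:single} on $e(-\theta\,\cdot)\mathbf 1_{[-CL,CL]}$ and $\mathbf 1_{[-CL,CL]}$. With Lemma \ref{l:class}, this gives $\|\widehat{w_{Q,B}}\|_\infty\lesssim H^{-c}L$. This proves \eqref{e:fourier}.

We may assume that $F,G$ are supported in $[-CL,CL]$. Let $\delta:=R^{-c_2/3}$, and write $F=F^\sharp+F^\flat$, where $\widehat{F^\sharp}=\hat F\,\mathbf 1_{|\hat F|>\delta L}$. Split $G$ in the same way. By Plancherel's theorem, $\widehat{F^\sharp}$ and $\widehat{G^\sharp}$ have $L^1$ norm $O(1/\delta)$. So all four pieces are bounded by $R$, and they have $\ell^2$ norm $O(L^{1/2})$. By \eqref{e:fourier},
\[ |A_L^{w-w^{\mathrm{maj}}}(F^\sharp,G^\sharp)|\lesssim R^{-c_2}\delta^{-2}=\delta \]
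pointwise.

It remains to treat the pairs $(F^\flat,G)$ and $(F^\sharp,G^\flat)$. For the weight $w$ we use Proposition \ref{p:unif}, exchanging $a$ and $b$ for the second pair. For the weight $w^{\mathrm{maj}}$, Lemma \ref{l:class}, Proposition \ref{p:single} and \eqref{e:crude} bound the mean over $y\in[L]$ of the supremum by
\[ \sum_{Q,B}Q^\epsilon\min\{H^{-c},H^4\delta\}\lesssim\delta^{c'}. \]
Every positive power of $\delta$ is $O((\log L)^{-2})$, so the proof is complete.
\end{proof}

\end{document}
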